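\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\ep}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Sharp weak subconvexity bounds for $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Consider a function $F(s)$ for which
\[F(s)=\sum_{n=1}^{\infty}a_nn^{-s}\quad\mbox{and}\quad
\log F(s)=\sum_{n=2}^{\infty}b_nn^{-s},\]
both series converging absolutely for $\sigma>1$. Put $\Phi(s)=\gamma(s)F(s)$, with
\[\gamma(s)=\eta Q^s\prod_{j=1}^k\Gamma(\lambda_js+\mu_j),\]
where $|\eta|=1$, $Q>0$, $\lambda_j>0$, and the complex numbers $\mu_j$ satisfy $\Re(\lambda_j+\mu_j)\ge\theta$ for some $\theta>0$. We assume that $\{s(1-s)\}^m\Phi(s)$ is entire of finite order for some integer $m\ge0$, and that
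\[\Phi(s)=\overline{\Phi(1-\overline{s})}.\]
The complexity of $F$ is measured by
\[C=Q\prod_{j=1}^k(1+|\mu_j|)^{\lambda_j},\]
which is essentially the square root of the usual analytic conductor.

When the real parts of the $\mu_j$ are fixed and positive, Heath-Brown \cite{HB} proved that
\begin{equation}\label{hb}
F(1/2)\ll C^{1/2}\exp\{4\sum_n|b_n|n^{-3/2}\}.
\end{equation}
Soundararajan \cite{S} obtained the weak subconvexity bound
\begin{equation}\label{sound}
F(1/2)\ll_{\ep}C^{1/2}(\log C)^{-1+\ep}
\end{equation}
for polynomial Euler products satisfying a weak Ramanujan hypothesis, namely that $\sum_{x<n\le ex}|b_n\log n|^2/(n\Lambda(n))$ is bounded, the sum being over prime powers. He observed that his method could at best save $\log C$, and asked for a larger power. In this note we find the true order of the saving under such hypotheses. It is $(\log C)/\log\log C$.

The upper bound needs no assumptions beyond those of the first paragraph.
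\begin{theorem}\label{t1}
Let $C\ge10$ and set
\[A=1+\sup_{x\ge1}\,x^{-1-1/\log C}\sum_{n\le x}|b_n|\log n.\]
Then
\[F(1/2)\ll C^{1/2}\exp\{4\sum_n|b_n|n^{-3/2}\}
\min\left\{1,\;A^2\,\frac{\log\log C}{\log C}\right\},\]
where the implied constant depends only on $m,k,\theta$ and the $\lambda_j$.
\end{theorem}

Absolute convergence ensures that $A$ is finite. If one has the Chebyshev bound
\begin{equation}\label{cheb}
\sum_{n\le x}|b_n|\log n\le A_0x\qquad(x\ge1),
\end{equation}
then the theorem gives
\begin{equation}\label{clean}
F(1/2)\ll_{A_0}C^{1/2}\,\frac{\log\log C}{\log C}.
\end{equation}
By Cauchy's inequality, (\ref{cheb}) follows from the weak Ramanujan hypothesis, so that (\ref{clean}) sharpens (\ref{sound}) whenever the latter applies. For example $L(1/2,{\rm sym}^2f)\ll w^{1/2}(\log\log w)/\log w$ for holomorphic Hecke eigenforms $f$ of level one and weight $w$. For entire $F$ one obtains bounds at $1/2+it$ on replacing $F(s)$ by $F(s+it)$, which does not alter $A$.

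One might expect that the factor $\log\log C$ could be removed. This is not so, even when the Ramanujan bound holds in full.
\begin{theorem}\label{t2}
Let $d\ge3\times10^5$ be an integer, and let $Q$ be sufficiently large in terms of $d$. Then there is a completely multiplicative sequence $a_n\in[-1,1]$, with $a_1=1$, for which $F(s)$ and
\[\Phi(s)=Q^s\,\Gamma\left(\frac{s+1}{2}\right)^dF(s)\]
are entire of finite order, $\Phi(s)=\Phi(1-s)$, and
\[F(1/2)\gg_d Q^{1/2}\,\frac{\log\log Q}{\log Q}.\]
\end{theorem}

These functions have $C\asymp_dQ$ and satisfy (\ref{cheb}) with an absolute constant $A_0$. They belong to the Selberg class \cite{Selb}, and they satisfy the axioms of \cite{S} if we take $\pi^dQ^2$ to be an integer. Thus (\ref{clean}) is best possible in every large degree, and those axioms do not imply even a saving of $\log C$. The examples are not automorphic. Indeed $\sum|a_p|/p$ converges, so they fail Selberg's conjecture on $\sum|a_p|^2/p$. They say nothing against the Lindel\"of Hypothesis for automorphic $L$-functions.
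\bigskip

Wattanawanichkul \cite[Theorem 1.3]{W} has made (\ref{sound}) uniform for entire Rankin--Selberg convolutions $L(s,\pi\times\pi')$ in which $\pi$ satisfies the Ramanujan conjecture. Writing $\fC$ for the analytic conductor of $\pi\times\pi'$, the bound there is $\fC(\pi')^{\ep}\fC^{1/4}(\log\fC)^{-1+\ep}$. In this situation $\sum|b_n|n^{-3/2}\ll1$ by \cite[\S2, Example 1]{ST}, and $A^2\ll\log\fC(\pi')$ by \cite[\S2.3]{W}. For large $\fC$ Theorem \ref{t1} therefore yields
\[L(1/2,\pi\times\pi')\ll\fC^{1/4}\,\frac{\log\log\fC}{\log\fC}\,\log\fC(\pi'),\]
with a constant depending only on the degrees. Soundararajan and Thorner \cite{ST} save a very small power of $\log C$ for all automorphic $L$-functions. We do not supersede that result, since $A$ is not known to be bounded in such generality. In the opposite direction, Conrey and Ghosh \cite{CG} showed that the Lindel\"of Hypothesis can fail in the $Q$-aspect if one of Selberg's axioms is omitted.

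Several of our tools are borrowed. The use of a multiplier to suppress the large values of $F$ near $\sigma=1$ comes from \cite{S}, though our multiplier is different. Introducing $F'/F$ to gain a logarithm is familiar from Hal\'asz's theorem, see \cite{GHS}. In Theorem \ref{t2} we pass from a continuous Euler product to a discrete one, as is done for Beurling primes by Diamond, Montgomery and Vorhauer \cite{DMV}. The correction procedure is in the spirit of the interpolation arguments of Kulikov, Nazarov and Sodin \cite{KNS}.
\bigskip

For Theorem \ref{t1} we write $\cL=\log C$ and $c=1+2/\cL$, so that $1<c\le2$. The argument rests on an estimate for the Fourier transform of the unimodular function
\[\Omega(t)=F(c+it)/\overline{F(c+it)}.\]
\begin{lemma}\label{l1}
Let $\omega$ be continuously differentiable, with $|\omega(t)|+|\omega'(t)|\le e^{-t^2/2}$, and put
\[J(v)=\int_{-\infty}^{\infty}\omega(t)\Omega(t)e^{ivt}dt.\]
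Then $J(\cL)\ll\min\{1,A^2\cL^{-1}\log\cL\}$.
\end{lemma}

To deduce the theorem we consider
\[\Psi(s)=\frac{\Phi(s)\{4s(1-s)\}^me^{(s-1/2)^2}}
{F(s+2c-1)\overline{F(2c-\overline{s})}}.\]
For $1-c\le\sigma\le c$ the denominator is holomorphic and bounded away from zero. Hence $\Psi$ is holomorphic in this strip, and decays rapidly there by the Phragm\'en--Lindel\"of theorem. Since $\Psi(s)=\overline{\Psi(1-\overline{s})}$, Cauchy's formula gives
\[\frac{\Phi(1/2)}{|F(2c-1/2)|^2}=\Psi(1/2)
=\frac1\pi\Re\int_{-\infty}^{\infty}\frac{\Psi(c+it)}{c-1/2+it}dt.\]
With $s=c+it$ the integrand is $e^2\gamma(1)\omega(t)\Omega(t)e^{i\cL t}$, where
\[\omega(t)=\frac{\gamma(s)}{\gamma(1)C^{s-1}}\cdot
\frac{\{4s(1-s)\}^me^{(s-1/2)^2}}{(s-1/2)F(3c-1+it)}.\]

For $\Re w\ge\theta$ one has $\Gamma'(w)/\Gamma(w)=\log(1+|w|)+O(1)$, whence
\[\gamma'(s)/\gamma(s)=\cL+O(\log(2+|t|))\qquad(1\le\sigma\le2).\]
The first factor of $\omega(t)$ and its derivative are therefore at most $\exp\{O((1+|t|)\log(2+|t|))\}$ in size. Put $\Theta=\sum|b_n|n^{-3/2}$. As $3c-1\ge2$, the function $1/F(3c-1+it)$ and its derivative are $O((1+\Theta)e^{\Theta})$. It follows that
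\[|\omega(t)|+|\omega'(t)|\ll e^{2\Theta}e^{-t^2/2}.\]
We also have $|F(2c-1/2)|^2\le e^{2\Theta}$. Finally $\gamma(1)/\gamma(1/2)\ll C^{1/2}$, by Stirling's formula for large $\mu_j$ and by the continuity of $1/\Gamma$ for bounded $\mu_j$. Theorem \ref{t1} now follows from the lemma.
\bigskip

We next prove Lemma \ref{l1}. The bound $J(v)\ll1$ is trivial. For $j\ge1$ we have
\begin{equation}\label{rj}
r_j:=\sum_{e^{j-1}<n\le e^j}|b_n|(\log n)n^{-c}\ll Ae^{-j/\cL}.
\end{equation}
Let $0<h\le1$. Then
\[|\Omega(t+h)-\Omega(t)|\le2\left|\sum_nb_nn^{-c-it}(n^{-ih}-1)\right|,\]
and $n^{-ih}-1\ll(\log n)\min(h,1/j)$ in the range of (\ref{rj}). We square, multiply by $e^{-t^2/2}$ and integrate. Each pair $n,n'$ acquires the weight $\sqrt{2\pi}\exp\{-\frac12\log^2(n/n')\}$, so that
\[\int_{-\infty}^{\infty}|\Omega(t+h)-\Omega(t)|^2e^{-t^2/2}dt
\ll\sum_{j\ge1}r_j^2\min(h,1/j)^2\ll A^2h.\]
Thus $\int|\phi(t+h)-\phi(t)|^2dt\ll A^2h$ for both $\phi=\omega\Omega$ and $\phi=t\omega\Omega$. Taking $h=1/N$ with $N\ge2$, we find from Plancherel's theorem that
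\[\int_{N/2\le|v|\le3N}\{|J(v)|^2+|J'(v)|^2\}dv\ll A^2/N.\]
Let $M_j$ be the maximum of $|J(v)|$ for $|v-j|\le1$. Then $M_j^2$ is bounded by a constant times the integral of $|J|^2+|J'|^2$ over the same interval, and Cauchy's inequality yields
\begin{equation}\label{mj}
\sum_{N\le|j|<2N}M_j\ll A.
\end{equation}

We now integrate $J(\cL)$ by parts, using
\[\Omega'(t)=-i\Omega(t)\sum_n(\log n)n^{-c}(b_nn^{-it}+\overline{b_n}n^{it}).\]
In view of (\ref{rj}) this produces
\begin{align*}
\cL|J(\cL)|&\ll1+\sum_n|b_n|(\log n)n^{-c}\{|J(\cL-\log n)|+|J(\cL+\log n)|\}\\
&\ll1+A\sum_{j=-\infty}^{\infty}e^{-|j|/\cL}M_j.
\end{align*}
Applying (\ref{mj}) with $N=2,4,8,\ldots$ we see that the last sum is $O(A\log\cL)$, as required.
\bigskip

We turn to Theorem \ref{t2}. The plan is to construct a continuous model for $F$, to transfer it to the primes, and to repair the functional equation by a fixed point argument. From now on implied constants may depend on $d$, and $Q$ is large. We set $\gamma(s)=Q^s\Gamma((s+1)/2)^d$ and
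\[X=(\pi/4)^{d/2}Q,\quad\cL=\log X,\quad Y=\exp(\cL^{1/2}),\quad
q(t)=X(1+|t|)^{d/2}.\]
For a measure $\nu$ on $[0,\infty)$ we write
\[\widehat\nu(s)=\int e^{-u(s-1)}d\nu(u),\qquad\|\nu\|_\delta=\int e^{\delta u}d|\nu|(u).\]
A function $g$ is identified with $g(u)du$, and $\Delta_u$ is the unit mass at $u$. We use the Paley--Wiener theorem in the following form. Suppose that $G(s)e^{ys}$ is holomorphic and bounded for $\sigma\ge\xi$, where $y\ge0$, and that $G$ is integrable on $\sigma=\xi$. Then $G=\widehat g$ for $\sigma>\xi$, where
\begin{equation}\label{pw}
g(u)=\frac1{2\pi}\int_{-\infty}^{\infty}G(\xi+it)e^{u(\xi-1+it)}dt,
\end{equation}
and $g(u)=0$ for $u<y$.

Let $K(w)=e^{w^2}/w$. For $3/4\le\xi\le3/2$, and $f$ bounded on $\Re z=\xi$, put
\[I_\xi f(s)=\frac1{2\pi i}\int_{(\xi)}f(z)\frac{\gamma(z)}{\gamma(s)}
\{K(z-s)+K(z-1+s)\}dz.\]
We define $\Pi f=I_\xi f$ for $1-\xi<\sigma<\xi$, and $Df=-I_\xi f$ for $\sigma>\xi$. These do not depend on $\xi$, so long as it ranges over a strip in which $f$ is holomorphic and bounded. The residue at $z=s$ shows that
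\[f=\Pi f+Df,\]
and we use this relation to continue $Df$ to the left. Plainly $\gamma\Pi f$ is invariant under $s\mapsto1-s$. Conversely, if $\gamma f$ is entire, invariant and bounded in vertical strips, then Cauchy's formula gives $\Pi f=f$. Thus $Df$ measures the failure of the functional equation.

By Stirling's formula, $\gamma(\xi+i\tau)/\gamma(s)\ll q(t)^{\xi-\sigma}\exp\{O(||\tau|-|t||)\}$ for $1/2\le\sigma\le2$. In this range we therefore have
\begin{equation}\label{ker}
I_\xi f(s)\ll\frac{q(t)^{\xi-\sigma}}{|\xi-\sigma|}
\int_{-\infty}^{\infty}|f(\xi+i\tau)|e^{-(|\tau|-|t|)^2/2}d\tau.
\end{equation}

Throughout, $T$ runs over $\cL,2\cL,4\cL,\ldots$, and we write
\[\ell=\log(XT),\qquad\cI(T)=\{t\in\R:T-\cL\le|t|\le2T\}.\]
We call a function $E$ \emph{small} if, for every $T$, it is holomorphic for $|\sigma-1|\le1/\ell$, $t\in\cI(T)$, and satisfies
\[\int_{\cI(T)}|E(\sigma+it)|dt\ll\ell^{-20}\qquad(|\sigma-1|\le1/\ell).\]
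For these $\sigma$ and $t$, the choice $\xi=1+2/\ell$ in (\ref{ker}) gives
\begin{equation}\label{loc}
Df(s)\ll|f(s)|+\ell\int_{-\infty}^{\infty}|f(1+2/\ell+i\tau)|e^{-(|\tau|-|t|)^2/2}d\tau.
\end{equation}

Let $\cG$ be the set of real measurable functions $g$ which vanish for $u<\log Y$ and otherwise satisfy
\begin{equation}\label{G}
|g(u)|\le\frac1{2u},\qquad\int_v^{\infty}|g(u)|du\le v^{-1/10}\quad(v\ge\cL^{3/4}).
\end{equation}
Our model is supplied by the following lemma.
\begin{lemma}\label{l2}
There is a function $g_0$, with $2g_0\in\cG$, such that $F_0=\exp(\widehat g_0)$ continues holomorphically to $\sigma>0$ and satisfies
\begin{align}
F_0(s)-1&\ll\cL^{-1/5}|s|^{-2}&&(\sigma\ge1-1/\cL),\label{2a}\\
D(F_0-1)(s)&\ll\exp(-\cL^{1/4})|s|^{-2}&&(|\sigma-1|\le1/\cL),\label{2b}\\
\Pi F_0(1/2)&\gg X^{1/2}\cL^{-1}\log\cL.\label{2c}
\end{align}
\end{lemma}

To pass to the primes we put $x_0=Y$ and $x_{i+1}=x_i+x_i^{2/3}$. Given $g\in\cG$ we set $a_p=0$ for $p\le Y$, and define $a_p$ for $x_i<p\le x_{i+1}$ by
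\begin{equation}\label{ap}
a_p\sum_{x_i<p'\le x_{i+1}}\frac1{p'}=\int_{\log x_i}^{\log x_{i+1}}g(u)du,
\end{equation}
where $p'$ runs over primes. By Ingham's theorem \cite{I}, the number of primes in $(x,x+x^{2/3}]$ is asymptotic to $x^{2/3}/\log x$. Hence $|a_p|\le1$. Now let
\[\mu=\sum_p\sum_{j\ge1}\frac{a_p^j}{jp^j}\Delta_{j\log p}-g(u)du,\qquad R=\widehat\mu,\]
so that
\begin{equation}\label{euler}
\prod_p(1-a_pp^{-s})^{-1}=\exp\{\widehat g(s)+R(s)\}\qquad(\sigma>1).
\end{equation}
The next lemma shows that the error $R$ is almost invisible to the functional equation. It is here that $d$ must be large.
\begin{lemma}\label{l3}
The following statements hold uniformly for $g\in\cG$. The function $R$ is holomorphic for $\sigma\ge9/10$, and $R(s)\ll|s|Y^{-1/5}$ there. We have $e^{|R(s)|}\ll\cL^2$ for $\sigma\ge1$, and also for $\sigma\ge1-1/\ell$, $|t|\le3T$. Finally, $D(e^R)$ is small.
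\end{lemma}
\bigskip

We deduce Theorem \ref{t2} from these lemmas. Take any $g\in\cG$ and put $f=F_0e^R$. Then
\[f=(F_0-1)+e^R+f_1,\qquad f_1=(F_0-1)(e^R-1).\]
In the two regions where Lemma \ref{l3} bounds $e^{|R|}$ we have
\[e^R-1\ll\cL^2\min(1,|s|Y^{-1/5}),\quad\mbox{whence}\quad
f_1\ll\cL^2Y^{-1/10}|s|^{-3/2}.\]
Thus $Df_1$ is small, by (\ref{loc}). So are $D(F_0-1)$ and $D(e^R)$, and hence $Df$ is small.

The function $f-Df$ satisfies the functional equation, but it grows too rapidly as $\sigma\to\infty$. To remedy this we define
\[PW(s)=\frac1{2\pi i}\int_{(2)}W(z)\frac{4Y^{z-s}}{(z-s)(2+s-z)^2}dz\qquad(0<\sigma<2).\]
If $|v(z)|\le1$ on $\Re z=1$, then (\ref{ker}) gives $Dv(z)\ll X^{-1}|z|^{-2}$ on $\Re z=2$. Consequently $PDv(s)\ll Y^2X^{-1}|s|^{-2}$ for $3/4\le\sigma\le3/2$. Since $f\ll\cL^2$ on $\sigma=1$, the series
\[V=\sum_{j\ge1}(PD)^jf\]
converges, and
\begin{equation}\label{V}
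V(s)\ll X^{-1/2}|s|^{-2}\qquad(3/4\le\sigma\le3/2).
\end{equation}
Moreover $V=PW$, where $W=D(f+V)$. We put
\[E=W-V=Df+DV-V,\qquad F=f-E.\]
By (\ref{V}), and (\ref{ker}) with $\xi=3/4$, both $V$ and $DV$ are small. Therefore $E$ is small. If $5/4<\sigma<2$ we may move the line of integration in $PW$ past $z=s$, to obtain
\[E(s)=-\frac1{2\pi i}\int_{(5/4)}W(z)\frac{4Y^{z-s}}{(z-s)(2+s-z)^2}dz.\]
This continues $E$ to the right, and shows that $E(s)Y^s$ is bounded for $\sigma\ge3/2$. For $1\le\sigma\le3/2$ the function $E$ grows at most polynomially, by (\ref{ker}).

In the strip $1<\sigma<3/2$ we have
\begin{equation}\label{F}
F=f+V-D(f+V)=\Pi(f+V).
\end{equation}
Taking $\xi=3/2$ we see that $\gamma F$ continues to $-1/2<\sigma<3/2$, that it is invariant under $s\mapsto1-s$, and that it is bounded for $-1/4\le\sigma\le5/4$. Since $F$ is bounded for $\sigma\ge5/4$, it follows that $\gamma F$ and $F$ are entire of finite order. To evaluate $F(1/2)$ we note that $f+V-F_0\ll\cL^2Y^{-1/5}|s|$ on $\sigma=1$. Hence (\ref{ker}), (\ref{2c}) and (\ref{F}) give
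\[F(1/2)=\Pi F_0(1/2)+O(X^{1/2}\cL^2Y^{-1/5})\gg X^{1/2}\cL^{-1}\log\cL.\]

It remains to choose $g$ so that $F$ is the Euler product (\ref{euler}). Averaging over discs of radius $1/(2\ell)$, we find that $E(s)\ll\ell^{-19}$ whenever $|\sigma-1|\le1/(2\ell)$ and $[t-1,t+1]\subseteq\cI(T)$. In particular $E\ll\cL^{-19}$ on $\sigma=1$, and the Phragm\'en--Lindel\"of theorem extends this to $\sigma\ge1$. In all these regions $1/f\ll\cL^2$, so that
\[G=\log(1-E/f)\]
is holomorphic there, with $G\ll\cL^2|E|$. We apply Cauchy's formula on circles of radius $1/(2\ell)$, and use again the fact that $E$ is small. This gives
\[\int_{-\infty}^{\infty}|G^{(j)}(1+it)|dt\ll\sum_T\cL^2\ell^{-18}\ll\cL^{-15}\qquad(j=0,1,2).\]
Since $G(s)Y^s$ is bounded for $\sigma\ge1$, we have $G=\widehat h$ with $h(u)=0$ for $u<\log Y$. The function $h$ is real, because $G$ is real on the real axis. Integrating twice by parts in (\ref{pw}) we obtain $h(u)\ll\cL^{-15}u^{-2}$. Thus $2h\in\cG$, and so $g_0+h\in\cG$ by convexity. By construction
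\begin{equation}\label{Fexp}
F=fe^G=\exp(\widehat g_0+\widehat h+R)\qquad(\sigma>1).
\end{equation}

We have now defined a map $g\mapsto g_0+h$ from $\cG$ to itself. The set $\cG$ is closed, bounded and convex in $L^2(\R)$, and is therefore compact and metrizable in the weak topology. Suppose that $g_n\to g$ weakly in $\cG$. Then each $a_p$ converges, and the tail bound in (\ref{G}) shows that the corresponding functions $R$, and hence $f$, converge pointwise and boundedly for $\sigma\ge1$. The series for $V$ converges uniformly in $g$. By dominated convergence, then, $V$, $E$ and $G$ converge pointwise for $1<\sigma<3/2$. Every weak limit point of the functions $h_n$ thus has transform $G$, and so equals $h$. Our map is therefore weakly continuous.

The Schauder--Tychonoff theorem states that a continuous self-map of a non-empty compact convex set in a Hausdorff locally convex space has a fixed point. We may therefore choose $g=g_0+h$. Comparing (\ref{Fexp}) with (\ref{euler}) we then have $F(s)=\prod_p(1-a_pp^{-s})^{-1}$, and Theorem \ref{t2} follows.
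\bigskip

We proceed to Lemma \ref{l2}. Let $\chi$ be the non-principal character modulo 4, let $1/2+it_0$ with $t_0=6.02\ldots$ be the first zero of $L(s,\chi)$ on the critical line, and put
\[\beta(s)=\left\{\frac{L(s,\chi)}{(s-1/2)^2+t_0^2}\right\}^d.\]
Then $\beta$ is entire, $\beta(1/2)>0$, and $\beta(s)\ll|s|^{-d}$ for $\sigma\ge1/2$. By (\ref{pw}), both $\beta(s)$ and $s^2\beta(s)$ are transforms of functions on $[0,\infty)$ which are $O(e^{-u/2})$. Our choice of $X$ makes $\gamma(s)X^{1-s}\beta(s)$ entire and invariant under $s\mapsto1-s$.

Let $\cN$ be the set of integers in $(\cL^{1/2},\cL^{2/3}]$, and let $\Sigma=\sum_{n\in\cN}1/n$, so that $\Sigma\sim\frac16\log\cL$. Given signs $\ep_n=\pm1$ we write
\[\phi(s)=\sum_{n\in\cN}\frac{\ep_n}{n}e^{-n(s-1)},\qquad
\psi(s)=\sum_{n\in\cN}\ep_ne^{n(s-1)}.\]
Then
\[\phi(s)\psi(s)=\Sigma+\sum_{0<|j|\le\cL^{2/3}}c_je^{-j(s-1)},\qquad
c_j=\sum_{n,\,n-j\in\cN}\frac{\ep_n\ep_{n-j}}{n}.\]
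We claim that the signs can be chosen so that $|c_j|\le1$ for all $j\ne0$, and
\begin{equation}\label{flat}
\phi(s)\ll\cL^{-1/4}\log\cL,\qquad\psi(s)\ll\cL^{1/3}\log\cL\qquad(\sigma=1-1/\cL).
\end{equation}
For independent random signs, Hoeffding's inequality \cite{H} shows that $|\sum\ep_nw_n|$ exceeds $x(\sum|w_n|^2)^{1/2}$ with probability at most $4e^{-x^2/4}$. Now $\phi$ and $\psi$ have period $2\pi$ in $t$, with derivatives $O(\cL^2)$. It therefore suffices to verify (\ref{flat}) at $O(\cL^3)$ points, and we may take $x=\log\cL$ at each. For fixed $j\ne0$ the products $\ep_n\ep_{n-j}$ are again independent random signs, so the same choice of $x$ gives $c_j\ll\cL^{-1/4}\log\cL$. The total probability of failure is $o(1)$, and the claim follows.

Let $\kappa>0$ be a small constant, depending on $d$. We define $F_0=S+B_1+B_2$, where $S(s)=\exp\{\kappa s^{-2}\phi(s)\}$ and
\[B_1(s)=\kappa^2\cL^{-1}\Sigma X^{1-s}\beta(s),\qquad
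B_2(s)=\kappa\cL^{-1}X^{1-s}\beta(s)s^2\psi(s).\]
By the maximum principle, the bounds in (\ref{flat}) hold for $\phi(s)$ and $X^{1-s}\psi(s)$ throughout $\sigma\ge1-1/\cL$. In this half-plane we therefore have $B_1+B_2\ll\cL^{-2/3}(\log\cL)|s|^{-2}$, and (\ref{2a}) follows. Since $1/S=1-\kappa s^{-2}\phi+O(|\phi|^2)$, we may write
\[\log F_0=\kappa s^{-2}\phi+\log\{1+(B_1+B_2)/S\}=\kappa s^{-2}\phi+G_1+G_2,\]
where
\[G_1=\kappa\cL^{-1}X^{1-s}\beta\,\{s^2\psi+\kappa(\Sigma-\phi\psi)\}\]
and, on the line $\sigma=1-1/\cL$,
\[G_2\ll\cL^{-1}|s|^{-2}\{\Sigma|\phi|+|\psi||\phi|^2\}+|B_1+B_2|^2\ll\cL^{-9/8}|s|^{-2}.\]
The essential point is that the large constant $\Sigma$ cancels in $G_1$.

Each of the three terms in $\log F_0$ is the transform of a real function vanishing for $u<\log Y$. For the first term this function is
\[\kappa\sum_{n\in\cN,\;n\le u}\ep_nn^{-1}(u-n)e^{n-u},\]
which is $O(\kappa/u)$ for all $u$, and $O(e^{-u/2})$ for $u\ge\cL^{3/4}$. For $G_1$, since $|c_j|\le1$, the function is
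\[\ll\kappa\cL^{-1}\sum_{|j|\le\cL^{2/3},\;j\le u-\cL}e^{-(u-\cL-j)/2}.\]
This is $O(\kappa/u)$, has total integral $O(\cL^{-1/3})$, and is $O(e^{-u/5})$ for $u\ge2\cL$. For $G_2$ the function is $O(\cL^{-9/8}e^{-u/\cL})$, by (\ref{pw}). Its integral over $u\ge v$ is thus $O(\cL^{-1/40}v^{-1/10})$. If $\kappa$ is small enough, the sum $g_0$ of these three functions therefore has $2g_0\in\cG$.

Finally, we have $\Pi B_1=B_1$ and $DB_1=0$. On $\sigma=1-\cL^{-2/3}$ one has $|\phi|\le e\Sigma\le\log\cL$, so that $S-1\ll\cL^2|s|^{-2}$. On $\sigma=3/4$ one has $\psi\ll Y^{-1/4}$, so that $B_2\ll X^{1/4}Y^{-1/4}|s|^{-2}$. Using these two lines in (\ref{ker}) we obtain (\ref{2b}), and also
\[\Pi F_0(1/2)=\kappa^2\beta(1/2)X^{1/2}\cL^{-1}\Sigma+O(X^{1/2}\exp(-\cL^{1/4})).\]
This gives (\ref{2c}).
\bigskip

There remains Lemma \ref{l3}. When $U$ is one of the numbers $\log x_i$, let $\mu_U$ be the restriction of $\mu$ to $[0,U]$, and put $R_U=\widehat\mu_U$. Disregard for the moment the higher powers of primes. By (\ref{ap}) the part of $\mu$ on $(\log x_i,\log x_{i+1}]$ then has total mass zero, and total variation at most $2\int|g|$, taken over this interval. The interval has length at most $x_i^{-1/3}$, so its contribution to $R(s)$ is $O(|s|x_i^{2/3-\sigma}\int|g|)$. The higher prime powers exceeding $e^U$ contribute $O(e^{-U/5})$ for $\sigma\ge9/10$. It follows that $R$ is holomorphic in this half-plane, and that
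\begin{equation}\label{RU}
R(s)-R_U(s)\ll|s|e^{-U/5}\qquad(\sigma\ge9/10).
\end{equation}
Taking $U=\log Y$ we obtain the first assertion of the lemma.

Now fix $T$, and let $U$ be the least of the $\log x_i$ with $U\ge20\log T+\cL^{4/5}$. Put $\delta=(\log U)/(20U)$. Then
\[\ell^{4/5}\le U\le20\ell,\qquad4/\ell\le\delta\le\cL^{-3/4}.\]
From (\ref{G}) we have $\int|g|\le\frac18\log\cL+1$. Dividing the range at $u=1/\delta$ we deduce that
\[\int_0^Ue^{\delta u}|g(u)|du\le e\left(\frac18\log\cL+1\right)+U^{1/20}\delta^{1/10}
\le\frac e8\log\cL+O(1).\]
By (\ref{ap}), the norm $\|\mu_U\|_\delta$ is at most three times this, plus $O(1)$. Hence
\begin{equation}\label{norm}
\|\mu_U\|_\delta\le2\log\cL.
\end{equation}
Letting $T\to\infty$ we get $|R|\le2\log\cL$ for $\sigma\ge1$. Moreover (\ref{RU}) gives
\begin{equation}\label{RU2}
R(s)-R_U(s)\ll T^{-3}\exp(-\cL^{4/5}/5)\qquad(9/10\le\sigma\le2,\ |t|\le3T),
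\end{equation}
and the second assertion follows.

For the last assertion we split $e^{R_U}$ into a short part and a bilinear part. Put $Z=dU/200$, and write $\nu^\flat$ and $\nu^\sharp$ for the restrictions of a measure $\nu$ to $[0,Z]$ and $(Z,\infty)$. For $0\le\alpha\le1$ let $\nu_\alpha$ be the convolution exponential of $\alpha\mu_U$, and set
\[\rho_\alpha=(\nu_\alpha^\flat*\mu_U)^\sharp.\]
Then $\rho_\alpha$ is supported on $(Z,Z+U]$. By (\ref{norm}) we have $\|\nu_\alpha\|_\delta\le\cL^2$ and $\|\rho_\alpha\|_\delta\le\cL^3$. Since $(\nu_\alpha*\mu_U)^\flat=(\nu_\alpha^\flat*\mu_U)^\flat$, we find that
\[\frac{\partial}{\partial\alpha}(\nu_\alpha^\flat*\nu_{1-\alpha})
=\{(\nu_\alpha*\mu_U)^\flat-\nu_\alpha^\flat*\mu_U\}*\nu_{1-\alpha}
=-\rho_\alpha*\nu_{1-\alpha}.\]
Integration gives $\nu_1=\nu_1^\flat+\int_0^1\rho_\alpha*\nu_{1-\alpha}\,d\alpha$, which is the first-passage decomposition familiar from compound Poisson processes. Thus
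\begin{equation}\label{split}
e^{R_U}=\widehat\nu_*+\int_0^1\widehat{\rho_\alpha}\;\widehat{\nu_{1-\alpha}^\sharp}\,d\alpha,
\qquad\nu_*=\nu_1^\flat+\int_0^1\rho_\alpha*\nu_{1-\alpha}^\flat\,d\alpha.
\end{equation}

The measure $\nu_*$ has $\|\nu_*\|_0\ll\cL^5$, and is supported on $[0,2Z+U]$. For $t\in\cI(T)$ one has
\[2Z+U\le dU/80\le\tfrac12\log q(t).\]
Here we use $q(t)\ge X(T/2)^{d/2}$ if $T>\cL$, and $q(t)\ge X$ if $T=\cL$. Hence $\widehat\nu_*\ll\cL^5q(t)^{1/8}$ on the line $\Re z=3/4$, and (\ref{ker}) shows that
\begin{equation}\label{short}
\int_{\cI(T)}|D\widehat\nu_*(\sigma+it)|dt\ll\cL^5\int_{\cI(T)}q(t)^{-1/10}dt\ll\ell^{-20}
\qquad(|\sigma-1|\le1/\ell).
\end{equation}

Now let $\nu$ be either $\rho_\alpha$ or $\nu_\alpha^\sharp$, and write
\[\nu=\sum_{n>e^Z}\frac{w_n}{n}\Delta_{\log n}+w(u)du.\]
The atoms of $\mu_U$ are majorized by those of the measure whose transform is $\log\zeta(s)$. Hence the atom of $\nu_\alpha$ at $\log n$ is at most $1/n$ in modulus, and $w_n\ll\log n$ in both cases. The density of the absolutely continuous part of $\nu_\alpha$ is at most $\exp(\|\mu_U\|_0)\sup|g|\le\cL^2$ in modulus, so that $w(u)\ll\cL^3$ in both cases. To the atomic part we apply the mean value theorem of Montgomery and Vaughan \cite{MV},
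\[\int_{-3T}^{3T}\left|\sum_nz_nn^{-it}\right|^2dt\ll\sum_n|z_n|^2(T+n),\]
noting that $e^Z>T$. To the remaining part we apply Plancherel's theorem. For $\sigma\ge1-\delta/4$ this yields
\begin{align*}
\int_{-3T}^{3T}|\widehat\nu(\sigma+it)|^2dt
&\ll\sum_{n>e^Z}|w_n|^2n^{-1+\delta/2}+\int_Z^{\infty}|w(u)|^2e^{\delta u/2}du\\
&\ll\|\nu\|_\delta\sup_{u\ge Z}\,(u+\cL^3)e^{-\delta u/2}\\
&\ll\cL^6U^{1-d/8000}.
\end{align*}
Since $U\ge\ell^{4/5}$ and $d\ge3\times10^5$, this is $O(\ell^{-21})$.

Put $f_2=e^R-\widehat\nu_*$. By (\ref{RU2}), (\ref{split}) and Cauchy's inequality we conclude that
\[\int_{-3T}^{3T}|f_2(\sigma+it)|dt\ll\ell^{-21}\qquad(1-1/\ell\le\sigma\le2).\]
We also have $f_2\ll\cL^5$ throughout $\sigma\ge1$. It therefore follows from (\ref{loc}) that
\[\int_{\cI(T)}|Df_2(\sigma+it)|dt\ll\ell\,(\ell^{-21}+\cL^5e^{-T^2/3})\ll\ell^{-20}
\qquad(|\sigma-1|\le1/\ell).\]
Together with (\ref{short}) this shows that $D(e^R)$ is small, and completes the proof.

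\end{document}
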